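\documentclass[11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

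\title[Nodal sets under a lower Ricci bound]{Nodal sets of harmonic functions under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level sets of a harmonic function $u$ on a manifold with $\Ric\ge -1$, or more generally on an $\RCD(-1,N)$ space. The classical upper bounds for nodal sets depend on the regularity of the metric in coordinates, which a lower Ricci bound does not control.

In the first part, we assume that $u$ is doubling and prove that the $r$-neighborhood of its nodal set in $B_1$ has volume at most $Cr\Vol(B_1)$. The constant depends only on the dimension and the doubling constant. The power of $r$ is sharp, and the space may be arbitrarily collapsed.

In the second part, we make no assumption on $u$. We show that the area of $\{u=t\}$ is integrable against every Frostman measure in $t$. In particular it belongs to $L^q$ for all $q<\infty$, and it is finite outside a set of levels of Hausdorff dimension zero.
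\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic principle for elliptic equations is that the growth of a solution controls the size of its zero set. In this paper we ask how much geometry this principle needs. Let $(X,d,\mm)$ be an $\RCD(-1,N)$ space with $2\le N<\infty$ and $\supp\mm=X$. The model case is a complete Riemannian manifold of dimension $N$ with $\Ric\ge-1$. We consider solutions of
\begin{equation}\label{e:harmonic}
\Delta u=0\quad\text{in }B_2(p)\subset X,
\end{equation}
and we write $Z_t=\{u=t\}$ and $Z=Z_0$. Balls without a specified center are centered at $p$, and $B_r(E)$ is the open $r$-neighborhood of a set $E$.

For $\Lambda\ge1$, we say that $u$ is \emph{$\Lambda$-doubling in $B_R(p)$} if it does not vanish identically there and
\begin{equation}\label{e:doubling}
\sup_{B_{2r}(x)}|u|\le\Lambda\sup_{B_r(x)}|u|\qquad\text{whenever } d(p,x)+2r<R.
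\end{equation}

\subsection{Nodal Volume Theorem}

Upper bounds for the $(n-1)$-dimensional measure of nodal sets go back to Donnelly--Fefferman \cite{DF} and Lin \cite{Lin} for analytic metrics, and to Hardt--Simon \cite{HS} and Han--Lin \cite{HL} for nonanalytic coefficients. Logunov \cite{Lo} obtained a bound polynomial in the doubling index. Estimates for tubular neighborhoods of nodal and critical sets were developed by Cheeger--Naber--Valtorta \cite{CNV} and Naber--Valtorta \cite{NV}. For H\"older coefficients unique continuation fails, and one imposes a doubling condition at all scales, as in the work of Huang--Jiang \cite{HJ1,HJ2}. In all these results the constants depend on the regularity of the metric in a coordinate chart.

A lower Ricci bound provides no such charts. The space can collapse, its singular set can be dense, and Deng--Zhao \cite{DZ1} showed that a nonzero harmonic function can vanish to infinite order. Lower bounds for nodal sets on $\RCD$ spaces were proved by Cavalletti--Farinelli \cite{CF} and De Ponti--Farinelli \cite{DPF}. The upper bound, whose link with unique continuation is pointed out in \cite{DZ2}, has to our knowledge remained open in this setting, even for doubling functions. We recall an announcement by J.~Chu, H.~Ge and W.~Jiang of a bound $C_\epsilon r^{1-\epsilon}$ for the volume of the $r$-neighborhood, on noncollapsed manifolds and under a growth assumption. We have no reference for it and do not use it.

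Our first theorem gives the sharp power of $r$, with no noncollapsing assumption.

\begin{theorem}\label{t:nodal}
Let $u$ solve \eqref{e:harmonic} and be $\Lambda$-doubling in $B_2$. Then for all $0<r\le1$,
\[
\mm\big(B_r(Z\cap B_1)\big)\le C(N,\Lambda)\,r\,\mm(B_1).
\]
In particular, on a complete manifold $M^n$ with $\Ric\ge-1$,
\[
\cH^{n-1}(Z\cap B_1)\le C(n,\Lambda)\Vol(B_1).
\]
\end{theorem}

\begin{remark}
A linear function on $\RR^n$ shows that the power of $r$ is optimal. The functions $\operatorname{Re}z^j$ on $\mathbb C$ show that the constant must depend on $\Lambda$. Our constant comes from a compactness argument and is not explicit.
\end{remark}

\begin{remark}
By \cite{DZ1}, a growth bound at the top scale does not imply \eqref{e:doubling}. We do not know whether such a bound alone suffices in Theorem \ref{t:nodal}. It does suffice on almost Euclidean balls, by Corollary \ref{c:euclidean} below.
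\end{remark}

The upper bound in Yau's conjecture on nodal sets of eigenfunctions is false for general smooth metrics \cite{OAI}. If the doubling constant is bounded at the wavelength scale, it holds with a constant that depends on the geometry only through the lower Ricci bound and the dimension.

\begin{corollary}\label{c:eigen}
Let $X$ be compact, and let $\varphi\not\equiv0$ satisfy $-\Delta\varphi=\lambda\varphi$ with $\lambda\ge1$. Suppose that $\sup_{B_{2\rho}(x)}|\varphi|\le\Lambda\sup_{B_\rho(x)}|\varphi|$ for all $x\in X$ and $\rho\le\lambda^{-1/2}$. Then for all $r>0$,
\[
\mm\big(B_r(\{\varphi=0\})\big)\le C(N,\Lambda)\sqrt\lambda\,r\,\mm(X).
\]
\end{corollary}

\begin{corollary}\label{c:euclidean}
For every $n$ and $\Lambda$ there is $\delta>0$ with the following property. Let $M^n$ be complete, with $\Ric\ge-\delta$ and $\Vol(B_{10}(p))\ge(1-\delta)\Vol(B_{10}(0^n))$. If $u$ is harmonic in $B_{10}$ and $0<\sup_{B_{10}}|u|\le\Lambda\sup_{B_1}|u|<\infty$, then $\cH^{n-1}(Z\cap B_1)\le C(n,\Lambda)$.
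\end{corollary}

\subsection{Level Set Theorem}

We now drop the doubling condition. The coarea formula and the gradient estimate bound the area of $Z_t$ in $L^1(dt)$. Our second theorem replaces $dt$ by any measure of positive dimension.

\begin{theorem}\label{t:level}
Let $u$ be a bounded solution of \eqref{e:harmonic} and let $0<s\le1$. Let $\nu$ be a measure on $\RR$ with $\nu(I)\le|I|^s$ for every interval $I$. Then for all $0<r\le1$,
\[
\int_\RR\mm\big(B_r(Z_t\cap B_1)\big)\,d\nu(t)\le C(N,s)\,r\,\mm(B_1)\Big(\osc_{B_2}u\Big)^s.
\]
\end{theorem}

Put $\cA(t)=\liminf_{j\to\infty}2^j\mm(B_{2^{-j}}(Z_t\cap B_1))$. This quantity bounds the perimeter of $\{u\ge t\}$ in $B_1$.

\begin{corollary}\label{c:level}
Let $u$ be a bounded solution of \eqref{e:harmonic} and put $\omega=\osc_{B_2}u$.
\begin{enumerate}
\item The set $\{t:\cA(t)=\infty\}$ has Hausdorff dimension zero.
\item $\|\cA\|_{L^q(\RR)}\le C(N,q)\,\mm(B_1)\,\omega^{1/q}$ for all $1\le q<\infty$.
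\item $\int_{B_1\setminus Z}|u|^{s-1}|\nabla u|\,d\mm\le C(N,s)\,\mm(B_1)\,\omega^s$ for all $0<s\le1$.
\end{enumerate}
\end{corollary}

\subsection{Outline}

The part of a level set where the gradient is not small is controlled by an energy estimate. The main task is to show that the remaining part has small codimension-one content. This plays the role of the hyperplane lemma in \cite{Lo}. If it failed, a limit space would carry a nonzero measure of codimension-one growth on which $\nabla u$ vanishes.

Section \ref{s:background} collects background and proves a trace inequality. In Section \ref{s:degenerate} we introduce these measures and choose one on a space that splits as many lines as possible, as in Federer's dimension reduction. In Section \ref{s:distance} we show that the Laplacian of a distance function must concentrate on this measure. That is already a contradiction in the setting of Theorem \ref{t:level}. In the setting of Theorem \ref{t:nodal} it produces a parallel vector field off the support of the measure, and Section \ref{s:cauchy} uses this field to prove uniqueness for the Cauchy problem. The main theorems are proved in Section \ref{s:proof}.

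The control of splitting functions outside sets of small codimension-one content, on which Section \ref{s:distance} relies in a quantitative form, is a technique of Bru\`e--Pasqualetto--Semola \cite{BPS} and Bru\`e--Naber--Semola \cite{BNS}.

\section{Background and Harmonic Functions}\label{s:background}

In this section we state the results on $\RCD$ spaces that we use, and prove three elementary lemmas.

\subsection{Calculus on $\RCD$ spaces}

Let $X$ be $\RCD(K,N)$ with $K\in[-1,0]$. The constants below depend only on $N$, for balls of radius at most $100$, and for all balls when $K=0$.

\begin{enumerate}
\item[(R1)] The space is proper and geodesic, $\mm$ is doubling, and spheres are $\mm$-null. The $(1,1)$-Poincar\'e inequality holds on balls \cite{Ra,HK}. Hence so do the Sobolev inequality, the local maximum principle for subharmonic functions, and the weak Harnack inequality for superharmonic functions \cite{BB}. For Lipschitz $f$, the gradient $|\nabla f|$ equals the local Lipschitz constant almost everywhere \cite{Ch}.

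\item[(R2)] Harmonic functions are locally Lipschitz, and $\esssup_{B_r}|\nabla h|\le Cr^{-1}\osc_{B_{2r}}h$ \cite{Ji}.

\item[(R3)] A \emph{test function} is a bounded Lipschitz function $f\in W^{1,2}$ with $\Delta f\in W^{1,2}$. There are cut-off test functions with scale invariant bounds on $|\nabla\eta|$ and $|\Delta\eta|$ \cite{MN}, so harmonic functions agree locally with test functions. For test functions $f,v,\phi$, the products $\nabla f\cdot\nabla v$ belong to $W^{1,2}$ and
\[
2\Hess f(\nabla v,\nabla\phi)=\nabla v\cdot\nabla(\nabla f\cdot\nabla\phi)+\nabla\phi\cdot\nabla(\nabla f\cdot\nabla v)-\nabla f\cdot\nabla(\nabla v\cdot\nabla\phi).
\]
For harmonic $h$ we have $\frac12\Delta|\nabla h|^2\ge|\Hess h|^2+K|\nabla h|^2$ in the weak sense \cite{G2}.

\item[(R4)] If $K=0$ and $b=d(y_0,\cdot)$, then $\Delta b$ is a Radon measure on $X\setminus\{y_0\}$ and $\Delta b\le(N/b)\mm$ \cite{G1,CM}.

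\item[(R5)] If $K=0$ and $X$ contains a line, then $X$ splits as a metric measure product $\RR\times Y$, where $Y$ is $\RCD(0,N-1)$ or a point \cite{G3}. A harmonic function on $X$ with $|\nabla f|=1$ is the $\RR$-coordinate of such a splitting \cite[Lemma 1.21]{ABS}.

\item[(R6)] Let $(X_i,p_i)$ be $\RCD(K_i,N)$ with $K_i\to0$ and $\mm_i(B_1(p_i))=1$. A subsequence converges in the pointed measured Gromov--Hausdorff sense to an $\RCD(0,N)$ space \cite{GMS}. Uniformly bounded harmonic functions $h_i$ on balls subconverge locally uniformly to a harmonic function $h$, and $|\nabla h_i|^2\mm_i\rightharpoonup|\nabla h|^2\mm$. If equi-Lipschitz functions $f_i$ converge to $f$ and the measures $\Delta f_i$ have locally uniformly bounded variation, then $\Delta f_i\rightharpoonup\Delta f$. See \cite{AH}.

\item[(R7)] If $K=0$, the heat kernel $H_t(x,\cdot)$ is a test function. Together with its gradient and its time derivative, it satisfies Gaussian upper bounds \cite{JLZ,Da}.
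\end{enumerate}

We write $\av{f}{r}(x)=\fint_{B_r(x)}f\,d\mm$, and
\[
X_{x,r}=\big(X,\ d/r,\ \mm/\mm(B_r(x)),\ x\big).
\]
A \emph{tangent cone} at $x$ is a limit of $X_{x,r_i}$ with $r_i\to0$. A \emph{blow-up} of a Lipschitz function $f$ at $x$ is a limit of $(f-f(x))/r_i$ along such a sequence.

\subsection{The pointwise gradient and the trace inequality}

For a harmonic function $h$ we define, at every point,
\[
g_h(x)=\lim_{r\to0}\ \esssup_{B_r(x)}|\nabla h|.
\]
The next lemma is the small scale form of an observation of Cheeger--Colding--Minicozzi \cite{CCM}.

\begin{lemma}\label{l:gradient}
If $K=0$ and $h$ is harmonic near $x$, then $\fint_{B_r(x)}\big||\nabla h|^2-g_h(x)^2\big|\to0$ as $r\to0$. Consequently every blow-up of $h$ at $x$ is harmonic, with gradient of constant length $g_h(x)$.
\end{lemma}

\begin{proof}
Let $G(r)=\esssup_{B_r(x)}|\nabla h|^2$. By (R3), the function $G(Cr)-|\nabla h|^2$ is nonnegative and superharmonic in $B_{Cr}(x)$. Its essential infimum on $B_r(x)$ is $G(Cr)-G(r)$, which tends to $0$. As the function is bounded, the weak Harnack inequality shows that its average over $B_r(x)$ tends to $0$. The second statement follows from (R6).
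\end{proof}

\begin{lemma}\label{l:null}
If $u$ is harmonic and $\Lambda$-doubling in $B_R(p)$, then $\mm(Z\cap B_R(p))=0$.
\end{lemma}

\begin{proof}
By \eqref{e:doubling} the interior of $Z$ is relatively closed in the connected set $B_R(p)$, so it is empty. For small $r$, choose $y\in B_r(x)$ with $|u(y)|\ge\frac12\sup_{B_r(x)}|u|>0$. By (R2) and \eqref{e:doubling}, $u$ has no zero in $B_{cr}(y)$, where $c=c(N,\Lambda)>0$. Hence $Z$ has no Lebesgue density point.
\end{proof}

\begin{lemma}[Trace Inequality]\label{l:trace}
Let $0<r\le\rho\le1/20$. Let $\sigma$ be a measure on $\bar B_1$ such that $\sigma(B_t(x))\le\mm(B_t(x))/t$ for all $x\in\supp\sigma$ and $r\le t\le1/10$. Then for $f\in W^{1,2}(B_{3/2})$,
\begin{align*}
\|\av{f}{r}-\av{f}{\rho}\|_{L^{3/2}(\sigma)}&\le C\rho^{1/3}\|\nabla f\|_{L^{3/2}(B_{3/2})},\\
\|\av{f}{r}\|_{L^{3/2}(\sigma)}&\le C\|f\|_{L^{3/2}(B_{3/2})}+C\|\nabla f\|_{L^{3/2}(B_{3/2})}.
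\end{align*}
\end{lemma}

\begin{proof}
Let $r\le t\le1/20$. By doubling, $\sigma(B_t(y))\le C\mm(B_t(y))/t$ for every $y$. So Fubini's theorem gives
\begin{equation}\label{e:fubini}
\int\av{\phi}{t}\,d\sigma\le\frac Ct\int_{B_{3/2}}\phi\,d\mm\qquad\text{for }\phi\ge0.
\end{equation}
For $t/2\le t'\le t$, the Poincar\'e inequality gives $|\av{f}{t}-\av{f}{t'}|^{3/2}\le Ct^{3/2}\av{|\nabla f|^{3/2}}{t}$. Thus
\[
\|\av{f}{t}-\av{f}{t'}\|_{L^{3/2}(\sigma)}\le Ct^{1/3}\|\nabla f\|_{L^{3/2}(B_{3/2})}.
\]
Summing over dyadic scales proves the first inequality. The second follows from the first with $\rho=1/20$, and from \eqref{e:fubini} with $\phi=|f|^{3/2}$.
\end{proof}

\section{Degenerate Measures and Blow-ups}\label{s:degenerate}

In this section we state the main technical result and begin its proof. We treat the two main theorems together by fixing $s\in[0,1]$. The case $s>0$ corresponds to Theorem \ref{t:level}. The case $s=0$ corresponds to Theorem \ref{t:nodal}, and then we also fix $\Lambda$.

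A harmonic function $u$ on $B_2(p)$ is \emph{normalized} if $u(p)=0$ and $\osc_{B_2}u\le1$. When $s=0$ we require in addition that $u$ be $\Lambda$-doubling in $B_2$, with $\sup_{B_1}|u|\ge\frac12\Lambda^{-3}$. For $x\in\bar B_1$ and $0<\rho\le1/10$ put
\[
\Phi(x,\rho)=\frac{\mm(B_\rho(x))}{\rho}\Big(\osc_{B_{8\rho}(x)}u\Big)^s,
\]
where the last factor is $1$ when $s=0$. Note that $\Phi$ is continuous and that $\Phi(x,\rho)\le\mm(B_\rho(x))/\rho$.

\begin{definition}
Let $u$ be normalized and $r\ge0$. A measure $\sigma$ on $\bar B_1$ is \emph{$r$-admissible} if
\[
\sigma(B_\rho(x))\le\Phi(x,\rho)\qquad\text{for all }x\in\supp\sigma\text{ and all positive }\rho\in[r,1/10],
\]
and if, when $s=0$, it is supported in $Z$. We call $(X,p,u,\sigma)$ a \emph{degenerate configuration} if $X$ is $\RCD(0,N)$, $u$ is normalized, $\sigma$ is $0$-admissible, and $g_u=0$ $\sigma$-almost everywhere.
\end{definition}

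This property is preserved if we restrict $\sigma$ to a Borel set, or multiply $\mm$ and $\sigma$ by the same constant.

\begin{theorem}\label{t:degenerate}
In every degenerate configuration, $\sigma=0$.
\end{theorem}

The proof is completed at the end of Section \ref{s:cauchy}.

\subsection{Compactness}

\begin{lemma}\label{l:compact}
Let $(X_i,p_i)$ be $\RCD(K_i,N)$ with $K_i\to0$ and $\mm_i(B_1(p_i))=1$. Let $u_i$ be normalized, and let $\sigma_i$ be $r_i$-admissible, where $0<r_i\to0$. Suppose that
\begin{equation}\label{e:small}
\int\av{|\nabla u_i|^2}{r_i}\,d\sigma_i\to0.
\end{equation}
Then a subsequence converges to a degenerate configuration $(X,p,u,\sigma)$, with $\sigma_i\rightharpoonup\sigma$ and $\sigma_i(X_i)\to\sigma(X)$. In particular, this applies to any sequence of degenerate configurations with $\mm_i(B_1(p_i))=1$.
\end{lemma}

\begin{proof}
Admissibility at radius $1/10$ gives $\sigma_i(X_i)\le C(N)$. By (R6) we may assume that the spaces, the functions and the measures converge. The limit $u$ is normalized. If $x\in\supp\sigma$, choose $x_i\in\supp\sigma_i$ with $x_i\to x$. Then
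\[
\sigma(B_\rho(x))\le\liminf_i\sigma_i(B_\rho(x_i))\le\lim_i\Phi_i(x_i,\rho)=\Phi(x,\rho),
\]
and $u(x)=0$ when $s=0$. So $\sigma$ is $0$-admissible.

By (R2), (R3) and the Caccioppoli inequality, the functions $f_i=|\nabla u_i|^2$ are bounded in $L^\infty\cap W^{1,2}(B_{3/2})$. Lemma \ref{l:trace} and \eqref{e:small} give $\limsup_i\int\av{f_i}{\rho}\,d\sigma_i\le C\rho^{1/3}$ for every $\rho\le1/20$. By (R6), $\av{f_i}{\rho}(x_i)\to\av{|\nabla u|^2}{\rho}(x)$ whenever $x_i\to x\in\bar B_1$. Therefore
\[
\int\av{|\nabla u|^2}{\rho}\,d\sigma\le C\rho^{1/3}.
\]
Letting $\rho\to0$ and using Lemma \ref{l:gradient}, we find $\int g_u^2\,d\sigma=0$.

For a sequence of degenerate configurations, dominated convergence allows us to choose $r_i$ so small that \eqref{e:small} holds.
\end{proof}

\subsection{Extremal configurations}

Suppose from now on that Theorem \ref{t:degenerate} is false. Let $k$ be the largest integer for which there is a degenerate configuration with $\sigma\ne0$ on a product $X=\RR^k\times Y$. By (R5), $0\le k\le N$. We call any such configuration \emph{extremal}. Let $\cR=\cR(X)$ be the set of points at which every tangent cone splits off $\RR^{k+1}$.

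\begin{lemma}\label{l:extremal}
In an extremal configuration, $Y$ is not a point and $\sigma(\cR)=0$.
\end{lemma}

\begin{proof}
The function $u$ is not constant. For $s>0$ this holds because $\Phi$ cannot vanish identically, and for $s=0$ it follows from the normalization. Suppose that $Y$ is a point. Then $u$ is a nonconstant harmonic function on a ball in $\RR^k$. Its critical set is covered by countably many submanifolds of codimension two, and is empty if $k=1$. Since $\sigma(B_\rho(x))\le C\rho^{k-1}$, we get $\sigma=0$, a contradiction.

Next, let $\varepsilon(x,r)$ be the distance from $X_{x,r}$ to the closed family of pointed $\RCD(0,N)$ spaces that split off $\RR^{k+1}$ and whose unit ball has measure one. Here we use any metric inducing the convergence in (R6). The function $\varepsilon$ is continuous, and $x\in\cR$ if and only if $\varepsilon(x,r)\to0$ as $r\to0$.

Suppose that $\sigma(\cR)>0$. By Egorov's theorem, after restricting $\sigma$ we may assume that $\varepsilon(x,r)\to0$ uniformly on $\supp\sigma$. For $i\ge10$ let
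\[
\Theta_i=\sup\Big\{\frac{\sigma(B_r(x))}{\Phi(x,r)}:\ x\in\supp\sigma,\ 0<r\le\frac1i\Big\}\in(0,1].
\]
Choose $(x_i,r_i)$ in this range for which the quotient is at least $\Theta_i/2$. On $X_{x_i,r_i}$ define
\[
u_i=\frac{u-u(x_i)}{\osc_{B_{8r_i}(x_i)}u},\qquad\sigma_i=\frac{\sigma|_{B_{r_i}(x_i)}}{\Theta_i\,\Phi(x_i,r_i)}.
\]
The denominator of $u_i$ is positive. For $s>0$ this holds because $\Phi(x_i,r_i)>0$, and for $s=0$ by Lemma \ref{l:null}. When $s=0$ we have $u(x_i)=0$, and three applications of \eqref{e:doubling} give the lower bound required of a normalized function. By the definition of $\Theta_i$, the measure $\sigma_i$ is $0$-admissible for $u_i$, and its mass is at least $1/2$.

Lemma \ref{l:compact} now gives a limit degenerate configuration with nonzero measure. Its space splits off $\RR^{k+1}$, because $\varepsilon(x_i,r_i)\to0$. This contradicts the choice of $k$.
\end{proof}

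\begin{lemma}\label{l:line}
Let $X=\RR^k\times Y$ be $\RCD(0,N)$ and let $x=(z,y)$. Let $f$ be Lipschitz near $x$ and constant on $\RR^k\times\{y\}$ near $x$. If every blow-up of $f$ at $x$ is harmonic with gradient of constant positive length, then $x\in\cR$. In particular, $x\in\cR$ if $f$ is harmonic near $x$ and $g_f(x)>0$.
\end{lemma}

\begin{proof}
A tangent cone at $x$ has the form $\RR^k\times Y_\infty$, and carries a blow-up $f_\infty$ that vanishes on the copy of $\RR^k$ through the base point. By (R5) there is a line through the base point on which $f_\infty$ is not constant. This line is not contained in that copy of $\RR^k$, so it projects to a line in $Y_\infty$. Hence $Y_\infty$ splits. The last statement follows from Lemma \ref{l:gradient}.
\end{proof}

\section{The Laplacian of a Distance Function}\label{s:distance}

In this section we prove Theorem \ref{t:degenerate} for $s>0$, and obtain a lower density bound for $s=0$.

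Fix an extremal configuration. Since $Y$ is not a point, after restricting $\sigma$ we can find $y_0\in Y$ such that
\[
b(z,y)=d_Y(y_0,y)
\]
is bounded below by a positive constant on $\supp\sigma$. On $\{b>0\}$ the measure $\Delta b$ is the product of Lebesgue measure and $\Delta_Yb$. Put
\[
\mu=|\Delta b|,\qquad\theta(x,r)=\frac{r\,\mu(B_r(x))}{\mm(B_r(x))}.
\]
Fix a compact neighborhood $U\subset\{b>0\}$ of $\supp\sigma$, so that $\mu(U)<\infty$. All balls in this section are centered in $\supp\sigma$ and are small enough to lie in $U$.

We have $\mu=2(\Delta b)^+-\Delta b$. Testing with a Lipschitz cut-off function and using (R4), we obtain
\begin{equation}\label{e:upper}
\theta(x,r)\le C(N)\qquad\text{for }r\le b(x)/4.
\end{equation}
Every blow-up $b_\infty$ of $b$ at a point of $\{b>0\}$ satisfies $|\nabla b_\infty|=1$. Indeed, $b_\infty$ is $1$-Lipschitz, and from every point there starts a ray along which it decreases with unit speed. If $\theta(x,r)\to0$, then $b_\infty$ is harmonic by (R6), and so $x\in\cR$ by Lemma \ref{l:line}. Lemma \ref{l:extremal} therefore gives
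\begin{equation}\label{e:limsup}
\limsup_{r\to0}\theta(x,r)>0\qquad\text{for $\sigma$-almost every }x.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:degenerate} for $s>0$]
Let $E_j$ be the set of points of $\supp\sigma$ where the upper limit in \eqref{e:limsup} exceeds $1/j$. Given $\epsilon>0$, Vitali's lemma provides disjoint balls $B_{r_l}(x_l)$ with $r_l\le\epsilon$ and $\theta(x_l,r_l)>1/j$, such that the balls $B_{5r_l}(x_l)$ cover $E_j$. Since $u$ is locally Lipschitz,
\[
\sigma(E_j)\le\sum_l\Phi(x_l,5r_l)\le C\epsilon^s\sum_l\frac{\mm(B_{r_l}(x_l))}{r_l}\le Cj\epsilon^s\mu(U).
\]
Hence $\sigma(E_j)=0$ for all $j$, which contradicts \eqref{e:limsup}.
\end{proof}

From now on $s=0$. The key point of the next lemma is that the exponent is larger than one.

\begin{lemma}\label{l:superlinear}
There are $\theta_0,c>0$, depending only on $N$, with the following property. If $x\in\supp\sigma$, $r\le\min\{1,b(x)/10\}$ and $\theta(x,4r)\le\theta\le\theta_0$ with $\theta>0$, then
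\[
\sigma(B_r(x))\le C(N)\,\theta^{1+c}\,\frac{\mm(B_r(x))}{r}.
\]
\end{lemma}

\begin{proof}
Write $x=(z,y)$. By scaling we assume that $r=1$ and $\mm_Y(B_1(y))=1$. In the first two steps we work in $Y$, with balls centered at $y$. There $|\Delta_Yb|(B_3)\le C\theta$.

\textbf{Step 1: Harmonic replacement.} Since $b(y)\ge10$, a definite fraction of the measure of $B_6$ lies outside $B_3$. So the Sobolev inequality $\|\phi\|_{2\chi}\le C\|\nabla\phi\|_2$ holds on $W^{1,2}_0(B_3)$, for some $\chi=\chi(N)>1$. Let $h$ be harmonic in $B_3$ with $w=b-h\in W^{1,2}_0(B_3)$.

We use the truncation argument of \cite{BG}. Testing $\Delta w=\Delta b$ with $\max\{-t,\min\{w,t\}\}$ gives $\int_{\{|w|<t\}}|\nabla w|^2\le Ct\theta$. The Sobolev inequality then gives $\mm_Y(|w|\ge t)\le C(\theta/t)^\chi$. Thus for $a>0$,
\[
\mm_Y(|\nabla w|>a)\le C(\theta/t)^\chi+Ct\theta/a^2.
\]
Taking $t=\theta(a/\theta)^{2/(1+\chi)}$ and $\kappa=2\chi/(1+\chi)>1$, we obtain
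\begin{equation}\label{e:weak}
\mm_Y(|\nabla w|>a)\le C(\theta/a)^\kappa,\qquad\int_{B_3}|\nabla w|\le C\theta.
\end{equation}

\textbf{Step 2: The set where $|\nabla h|$ is small.} By the maximum principle and (R2), $|\nabla h|\le C$ on $B_{5/2}$. Since $|\nabla b|=1$, \eqref{e:weak} gives $\int_{B_{5/2}}\big||\nabla h|^2-1\big|\le C\theta$. The function $|\nabla h|^2$ is subharmonic, so $|\nabla h|^2\le1+C_0\theta$ on $B_2$ for some $C_0=C_0(N)>0$. Therefore
\[
f=1+C_0\theta-|\nabla h|^2
\]
is nonnegative and superharmonic in $B_2$, and $\int_{B_2}f\le C\theta$.

Let $\bar f=\min\{f,1\}$. Let $\eta$ be a cut-off function as in (R3), supported in $B_2$ and equal to $1$ on $B_{3/2}$. Testing with $\eta(1-\bar f)\ge0$ gives
\[
\int\eta|\nabla\bar f|^2\le\int(1-\bar f)\nabla\bar f\cdot\nabla\eta=-\int\Big(\bar f-\frac{\bar f^2}2\Big)\Delta\eta\le C\theta.
\]
Put $\zeta=(\bar f-1/2)_+$ and $W=\{f>1/2\}\cap B_{3/2}$. If $\theta_0$ is small, then $|\nabla h|<3/4$ on $W$, so $|\nabla w|>1/4$ there. By \eqref{e:weak}, $\mm_Y(W)\le C\theta^\kappa$. H\"older's inequality now yields
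\begin{equation}\label{e:zeta}
\int_{B_{3/2}}\big(\zeta^{3/2}+|\nabla\zeta|^{3/2}\big)\le\mm_Y(W)+C\theta^{3/4}\mm_Y(W)^{1/4}\le C\theta^{1+(\kappa-1)/4}.
\end{equation}

\textbf{Step 3: Conclusion.} Regard $h$ and $\zeta$ as functions on $\RR^k\times B_2\subset X$. Then $h$ is harmonic and independent of the $\RR^k$ variable. By Lemmas \ref{l:line} and \ref{l:extremal}, $g_h=0$ at $\sigma$-almost every point of $B_1(x)$. Near such a point $f\ge1$, and so $\zeta=1/2$. Apply the second inequality of Lemma \ref{l:trace} to $\zeta$ and $\sigma|_{B_1(x)}$, and let the averaging radius tend to $0$. By Fatou's lemma and \eqref{e:zeta}, we get $\sigma(B_1(x))\le C\theta^{1+c}$ with $c=(\kappa-1)/4$.
\end{proof}

\begin{proposition}\label{p:lower}
We have $\liminf_{r\to0}\theta(x,r)>0$ for $\sigma$-almost every $x$.
\end{proposition}

\begin{proof}
Let $E$ be the set of $x\in\supp\sigma$ with $0=\liminf_{r\to0}\theta(x,r)<\limsup_{r\to0}\theta(x,r)$. By \eqref{e:limsup} it suffices to show that $\sigma(E)=0$.

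Fix $\epsilon\in(0,\theta_0)$. We claim that for each $x\in E$ there are arbitrarily small $r$ with
\begin{equation}\label{e:goodscale}
\theta(x,20r)\le\min\{\epsilon,\theta(x,r)\}.
\end{equation}
Choose a small $r_0$ with $\theta(x,r_0)\le\epsilon'$, where $\epsilon'\le\epsilon$. If the sequence $\theta(x,20^{-j}r_0)$ were decreasing, doubling would give $\limsup_{r\to0}\theta(x,r)\le C\epsilon'$. This is false when $\epsilon'$ is small. The first step at which the sequence fails to decrease gives \eqref{e:goodscale}.

For such an $r$ we have $\theta(x,20r)>0$, and Lemma \ref{l:superlinear} at radius $5r$ gives
\[
\sigma(B_{5r}(x))\le C\epsilon^c\,\theta(x,r)\,\frac{\mm(B_r(x))}r=C\epsilon^c\mu(B_r(x)).
\]
By Vitali's lemma, $\sigma(E)\le C\epsilon^c\mu(U)$. Now let $\epsilon\to0$.
\end{proof}

\section{Uniqueness for the Cauchy Problem}\label{s:cauchy}

In this section we finish the proof of Theorem \ref{t:degenerate}. The following proposition replaces the classical uniqueness theorem for the Cauchy problem on a hyperplane. The set $S$ is not assumed to be rectifiable.

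\begin{proposition}\label{p:cauchy}
Let $X$ be $\RCD(0,N)$. Let $b$ be a Lipschitz function on $X$ with $|\nabla b|=1$ and $\Delta b=-\mu$, where $\mu$ is a nonzero nonnegative Radon measure with support $S$. Assume the following.
\begin{enumerate}
\item There is $c_0>0$ such that $\mu(B_r(x))\ge c_0\,\mm(B_r(x))/r$ for all $x\in S$ and $r\le1$.
\item Every harmonic function $v$ on $X$ that vanishes on $S$ satisfies $g_v=0$ $\mu$-almost everywhere.
\end{enumerate}
If $u$ is harmonic on $X$, has polynomial growth and vanishes on $S$, then $\mm(\{u=0\})>0$.
\end{proposition}

\begin{proof}
Let $v$ be harmonic, of polynomial growth and zero on $S$. Put $w=\nabla b\cdot\nabla v$. We first show that $w$ has the same three properties. Its polynomial growth follows from (R2).

\textbf{Step 1: The boundary terms vanish.} For small $r$ and $y\in B_{2r}(S)$, assumption (1) gives $\mu(B_{3r}(y))\ge c\,\mm(B_{3r}(y))/r$. By Fubini's theorem, for locally bounded $\psi\ge0$,
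\[
\frac1r\int_{B_{2r}(S)\cap B_R}\psi\,d\mm\le C\int_{B_{R+1}}\av{\psi}{3r}\,d\mu.
\]
Taking $\psi=1$ shows that $\mm(S)=0$. Taking $\psi=|\nabla v|$, and using (2) and dominated convergence, we get
\begin{equation}\label{e:boundary}
\lim_{r\to0}\frac1r\int_{B_{2r}(S)\cap B_R}|\nabla v|\,d\mm=0\qquad\text{for every }R.
\end{equation}

\textbf{Step 2: The function $w$ is harmonic on $X$.} On $X\setminus S$ the function $b$ is harmonic with $|\nabla b|=1$, so $\Hess b=0$ there by (R3). Let $\phi$ be a test function, and let $\psi$ be Lipschitz with compact support in $X\setminus S$. Multiply the formula for $\Hess b(\nabla v,\nabla\phi)$ by $\psi$ and integrate by parts. As $\Delta b=\Delta v=0$ near $\supp\psi$, we obtain the Rellich type identity
\[
\int\psi\,w\,\Delta\phi=\int\Big[(\nabla v\cdot\nabla\phi)\nabla b-(\nabla b\cdot\nabla\phi)\nabla v-w\nabla\phi\Big]\cdot\nabla\psi.
\]
The right side is at most $3\int|\nabla v||\nabla\phi||\nabla\psi|$ in absolute value. Take
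\[
\psi=\eta\,\min\big\{1,(d(\cdot,S)/r-1)_+\big\},
\]
where $\eta$ is Lipschitz with compact support, and let $r\to0$. By \eqref{e:boundary},
\[
\Big|\int\eta\,w\,\Delta\phi\Big|\le3\int|\nabla v||\nabla\phi||\nabla\eta|.
\]
Now choose $\phi=H_t(x,\cdot)$ and let $\eta$ increase to $1$ with $|\nabla\eta|\le1$. By (R7) and the polynomial growth of $|\nabla v|$, we find $\int w\,\partial_tH_t(x,\cdot)\,d\mm=0$. So the heat flow of $w$ is independent of time. It converges to $w$ in $L^1_{\rm loc}$ as $t\to0$. Hence $w$ agrees almost everywhere with a harmonic function on $X$.

The continuous representative of $w$ satisfies $|w|\le g_v$ everywhere. By (2), $g_v$ vanishes on a dense subset of $S$. Therefore $w=0$ on $S$.

\textbf{Step 3: Iteration.} Define $v_0=u$ and $v_{j+1}=\nabla b\cdot\nabla v_j$. By the above, every $v_j$ is harmonic and vanishes on $S$. By (R2), each step lowers the order of growth by one, and a harmonic function of sublinear growth is constant. So $v_{J+1}\equiv0$ for some $J$. The function $Q=\sum_{j=0}^Jv_j^2$ vanishes on $S$, and
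\[
|\nabla b\cdot\nabla Q|=2\Big|\sum_{j=0}^Jv_jv_{j+1}\Big|\le2Q.
\]
Choose a compactly supported Lipschitz function $\eta\ge0$ with $\int\eta\,d\mu>0$. Testing $\Delta b=-\mu$ with $\eta(1-Q/\epsilon)_+$ gives
\[
0<\int\eta\,d\mu=\int\nabla b\cdot\nabla\big(\eta(1-Q/\epsilon)_+\big)\,d\mm\le\int_{\{Q<\epsilon\}}\big(|\nabla\eta|+2\eta\big)\,d\mm.
\]
Letting $\epsilon\to0$, we conclude that $\mm(\{Q=0\})>0$. Finally, $\{Q=0\}\subset\{u=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degenerate} for $s=0$]
We keep the notation of Section \ref{s:distance}. By Proposition \ref{p:lower}, there are $c_0>0$ and a compact set $F\subset\supp\sigma$ with $\sigma(F)>0$ such that
\begin{equation}\label{e:F}
u=g_u=0\ \text{ on }F,\qquad\theta(x,r)\ge c_0\ \text{ for all }x\in F\text{ and }r\le c_0.
\end{equation}

\textbf{Claim:} For $\sigma$-almost every $x\in F$,
\begin{equation}\label{e:density}
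\lim_{r\to0}\frac{r\,\mu(B_r(x)\setminus F)}{\mm(B_r(x))}=0.
\end{equation}

Let $F_\epsilon$ be the set of $x\in F$ where the upper limit exceeds $\epsilon$. For any open set $O$ with $F\subset O\subset U$, Vitali's lemma and admissibility give $\sigma(F_\epsilon)\le C\epsilon^{-1}\mu(O\setminus F)$. The right side tends to $0$ as $O$ shrinks to $F$. This proves the claim.

Fix $x\in F$ satisfying \eqref{e:density}. Choose $r_i\to0$ such that $X_{x,r_i}$ converges to $X_\infty=\RR^k\times Y_\infty$, and such that
\[
b_i=\frac{b-b(x)}{r_i}\to b_\infty,\qquad u_i=\frac{u}{\sup_{B_{r_i}(x)}|u|}\to u_\infty,\qquad\mu_i=\frac{r_i\,\mu}{\mm(B_{r_i}(x))}\rightharpoonup\mu_\infty.
\]
This is possible by \eqref{e:doubling} and \eqref{e:upper}. The function $u_\infty$ is harmonic, nonzero and $\Lambda$-doubling on all balls of $X_\infty$. So it has polynomial growth, and its zero set is null by Lemma \ref{l:null}.

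By (R4) the positive part of $\Delta b_i$ tends to $0$. Hence $\Delta b_\infty=-\mu_\infty$, and we already know that $|\nabla b_\infty|=1$. Since $b_\infty$ is independent of the $\RR^k$ variable, the set $S=\supp\mu_\infty$ is invariant under translations of $\RR^k$.

By \eqref{e:density}, the restrictions $\mu_i|_F$ also converge to $\mu_\infty$. Thus each point of $S$ is a limit of points of $F$. It follows from \eqref{e:F} that $\mu_\infty\ne0$, that $u_\infty=0$ on $S$, and that assumption (1) of Proposition \ref{p:cauchy} holds.

It remains to check assumption (2). Let $x'\in S$ be the limit of points $x_i'\in F$. In $X_{x,r_i}$, consider the base point $x_i'$, the function $u_i/\osc_{B_8(x_i')}u_i$, and the measure $C^{-1}\mu_i|_{F\cap B_1(x_i')}$, with $C$ as in \eqref{e:upper}. By \eqref{e:upper} and \eqref{e:F}, these form a degenerate configuration for large $i$. By Lemma \ref{l:compact}, so does their limit. Its measure dominates $C^{-1}\mu_\infty|_{B_1(x')}$, so the limit is extremal. Lemma \ref{l:extremal} then gives $\mu_\infty(\cR(X_\infty)\cap B_1(x'))=0$. As $x'$ is arbitrary,
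\[
\mu_\infty(\cR(X_\infty))=0.
\]
Now let $v$ be harmonic on $X_\infty$ and zero on $S$. Then $v$ vanishes on the copy of $\RR^k$ through each point of $S$. By Lemma \ref{l:line}, every point of $S$ with $g_v>0$ lies in $\cR(X_\infty)$. This proves assumption (2).

Proposition \ref{p:cauchy} now says that the zero set of $u_\infty$ has positive measure, a contradiction.
\end{proof}

\section{Proof of the Main Theorems}\label{s:proof}

In this section $X$ is $\RCD(-1,N)$. As before $s\in[0,1]$ is fixed, and so is $\Lambda$ when $s=0$. To a ball we assign the weight
\[
\Psi(B_R(x))=\frac{\mm(B_R(x))}{R}\Big(\osc_{B_{2R}(x)}u\Big)^s.
\]

\subsection{Covering the set where the gradient is small}

\begin{proposition}\label{p:cover}
There is $\delta\in(0,1/10)$, depending only on $N$, $s$ and, when $s=0$, $\Lambda$, with the following property. Let $R\le\delta$, and let $u$ be harmonic in $B_{2R}(x)$ with $0<\omega=\osc_{B_{2R}(x)}u<\infty$. When $s=0$, assume that $u(x)=0$ and that $u$ is $\Lambda$-doubling in $B_{2R}(x)$. For $0<r\le\delta R$ let
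\[
D=\big\{y\in B_R(x):\ \av{|\nabla u|^2}{r}(y)\le(\delta\omega/R)^2\big\},
\]
and intersect this set with $Z$ when $s=0$. Then $D$ is covered by finitely many balls $B_{R_l}(x_l)$ with $x_l\in D$ and $r\le R_l\le\frac25R$, such that
\[
\sum_l\Psi(B_{R_l}(x_l))\le\frac12\Psi(B_R(x)).
\]
\end{proposition}

\begin{proof}
After rescaling, and subtracting a constant when $s>0$, we may assume that $R=\omega=\mm(B_1(x))=1$ and $u(x)=0$. Then $X$ is $\RCD(-\delta^2,N)$, $u$ is normalized with base point $x$, and $\Psi(B_1(x))=1$.

We use a discrete form of Frostman's construction. Let $P$ be a maximal $r$-separated subset of $D$; it is finite. Among all nonnegative measures $\sigma$ on $P$ with
\[
\sigma(\bar B_\rho(y))\le\Phi(y,\rho)\qquad\text{for all }y\in P\text{ and }r\le\rho\le1/10,
\]
choose one of maximal mass. Each point of $P$ lies in a ball $\bar B_\rho(y)$ for which equality holds. Otherwise we could increase its weight, because $\rho\mapsto\Phi(y,\rho)-\sigma(\bar B_\rho(y))$ is lower semicontinuous.

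By Vitali's lemma, there are disjoint balls $\bar B_{\rho_l}(x_l)$ of this kind such that the balls $\bar B_{3\rho_l}(x_l)$ cover $P$. With $R_l=4\rho_l$, the balls $B_{R_l}(x_l)$ cover $D$, and
\[
\sum_l\Psi(B_{R_l}(x_l))\le C(N)\sum_l\Phi(x_l,\rho_l)\le C(N)\,\sigma(X).
\]
The measure $\sigma$ is $r$-admissible with $r\le\delta$, and
\[
\int\av{|\nabla u|^2}{r}\,d\sigma\le\delta^2\sigma(X)\le C(N)\delta^2.
\]
By Lemma \ref{l:compact} and Theorem \ref{t:degenerate}, $\sigma(X)$ tends to $0$ as $\delta\to0$, uniformly over all data. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{t:nodal} and Theorem \ref{t:level}}

For Theorem \ref{t:nodal}, take $s=0$ and let $\nu$ be the Dirac mass at $0$. We may assume that $u$ is bounded, since only a relatively compact part of $B_2$ is used. Fix $r$ and define
\[
J(E)=\int_\RR\mm\big(B_r(E\cap Z_t)\big)\,d\nu(t).
\]
This set function is monotone and subadditive. We apply it to $\sigma$-compact sets, for which the integrand is Borel. Let $\delta$ be as in Proposition \ref{p:cover}. If $r>\delta$ the estimate is trivial, so assume that $r\le\delta$.

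Consider a ball $B=B_R(x)$ with $r\le R\le\delta$ and $d(p,x)+2R<2$. When $s=0$, assume that $x\in Z$. Put $\omega=\osc_{B_{2R}(x)}u$. The set $u(B)$ lies in an interval of length $\omega$, so $\nu(u(B))\le\omega^s$. There are three cases.

\textbf{Case 1:} $\omega=0$. By Lemma \ref{l:null} this happens only when $s>0$. Then $J(B)=0$.

\textbf{Case 2:} $\omega>0$ and $r>\delta R$. Then
\[
J(B)\le\mm(B_{2R}(x))\,\omega^s\le C\delta^{-1}r\,\Psi(B).
\]

\textbf{Case 3:} $\omega>0$ and $r\le\delta R$. Let
\[
E=\big\{y\in B:\ \av{|\nabla u|^2}{r}(y)>(\delta\omega/R)^2\big\}.
\]
Fix $t$, and let $\{y_l\}$ be a maximal $2r$-separated subset of $E\cap Z_t$. The balls $B_r(y_l)$ are disjoint. By (R2) they lie in $B_{5R/4}(x)\cap\{|u-t|<\tau\}$, where $\tau=C\omega r/R$. Test the equation with a cut-off function times the truncation of $u-t$ at height $\tau$. This gives
\[
\int_{B_{5R/4}(x)\cap\{|u-t|<\tau\}}|\nabla u|^2\le C\,\frac{\tau\omega}{R^2}\,\mm(B).
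\]
Consequently,
\[
\mm\big(B_r(E\cap Z_t)\big)\le C\sum_l\mm(B_r(y_l))\le C\frac{R^2}{\delta^2\omega^2}\cdot\frac{\tau\omega}{R^2}\,\mm(B)=C\delta^{-2}\,\frac rR\,\mm(B).
\]
Integrating in $t$, we get $J(E)\le C\delta^{-2}r\Psi(B)$. Proposition \ref{p:cover} covers $B\setminus E$, or its intersection with $Z$ when $s=0$. Therefore
\[
J(B)\le C\delta^{-2}r\,\Psi(B)+\sum_lJ(B_{R_l}(x_l)),\qquad\sum_l\Psi(B_{R_l}(x_l))\le\frac12\Psi(B).
\]

The new balls satisfy the conditions imposed on $B$, because $R_l\ge r$ and $d(x,x_l)+2R_l<2R$. Their radii are smaller by a factor of at least $5/2$, so the iteration stops after finitely many steps. The total weight is halved at each step. Hence in all cases
\[
J(B)\le C\delta^{-2}r\,\Psi(B).
\]
Finally, cover $B_1$, or $Z\cap B_1$ when $s=0$, by $C(N,\delta)$ balls of radius $\delta$ centered in that set. Summing over them gives
\[
J(B_1)\le C\,r\,\mm(B_1)\Big(\osc_{B_2}u\Big)^s.
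\]
This proves Theorem \ref{t:level} and the first estimate of Theorem \ref{t:nodal}.

On a smooth manifold $M^n$, all sufficiently small balls of radius $r$ centered in $B_1$ have volume at least $c(n)r^n$. So a $2r$-separated subset of $Z\cap B_1$ has at most $C(n,\Lambda)r^{1-n}\Vol(B_1)$ points. Letting $r\to0$ gives the bound on the Hausdorff measure. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{c:level}]
By Theorem \ref{t:level} and Fatou's lemma,
\[
\int\cA\,d\nu\le C(N,s)\,\mm(B_1)\,\omega^s
\]
for every $\nu$ as in that theorem.

If the Borel set $\{\cA=\infty\}$ had positive dimension, Frostman's lemma would give a nonzero such $\nu$ carried by it, for some $s>0$. This proves (1).

For (2), take $s=1/q$ and $d\nu=f\,dt$, where $f\ge0$ and $\|f\|_{L^{q'}}\le1$, and use duality.

For (3), the Lipschitz functions $(1-2^jd(\cdot,\{u\ge t\}))_+$ converge to the indicator function of $\{u\ge t\}$. This shows that $\Per(\{u\ge t\},B_1)\le\cA(t)$. Now apply the coarea formula \cite{Mi,GH} and take $d\nu=\frac s2|t|^{s-1}dt$.
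\end{proof}

\begin{proof}[Proof of Corollary \ref{c:eigen}]
After multiplying the distance by $\sqrt\lambda$ we may assume that $\lambda=1$, and then that $r\le1$. The doubling assumption implies that $\varphi$ does not vanish on any ball. The function $u(x,\tau)=e^\tau\varphi(x)$ is harmonic on the $\RCD(-1,N+1)$ space $X\times\RR$. It is $e^2\Lambda$-doubling in every ball of radius $2$, and its nodal set is $\{\varphi=0\}\times\RR$. Theorem \ref{t:nodal} gives
\[
\mm\big(B_r(\{\varphi=0\}\cap B_{1/2}(x))\big)\le Cr\,\mm(B_1(x))\qquad\text{for all }x\in X.
\]
Sum this over a maximal $\frac12$-separated subset of $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:euclidean}]
We show that $u$ is $C(n,\Lambda)$-doubling in $B_2$. The argument uses the gaps between the degrees of harmonic polynomials. It goes back to the three annulus lemma of Simon \cite{Si}, and is used for rough coefficients in \cite{HJ1,HJ2}.

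Normalize $\sup_{B_{10}}|u|=1$, and put $I(x,r)=\av{u^2}{r}(x)$. By Colding's theorems \cite{Co} and the Bishop--Gromov inequality, as $\delta\to0$ the ball $B_{10}$ converges to a Euclidean ball. So do all the rescaled balls $B_r(x)$ with $x\in B_2$ and $r\le4$, uniformly in $x$ and $r$. By (R6) and unique continuation in $\RR^n$, if $\delta$ is small then $I(x,1/8)\ge c(n,\Lambda)>0$ for all $x\in B_2$. Hence there is $\gamma=\gamma(n,\Lambda)\in\frac12+\mathbb N$ with $I(x,1)\le4^\gamma I(x,1/2)$.

We claim that if $\delta$ is small, then for all $x\in B_2$ and $r\le1/2$,
\[
I(x,2r)\le4^\gamma I(x,r)\quad\Longrightarrow\quad I(x,r)\le4^\gamma I(x,r/2).
\]
If not, a rescaled limit is a harmonic function on $B_2(0^n)$ with $I(1)=1$, $I(2)\le4^\gamma$ and $I(1/2)\le4^{-\gamma}$. Expanding in spherical harmonics gives $I(\rho)=\sum_ja_j\rho^{2j}$ with $a_j\ge0$. Then
\[
\sum_ja_j\big(4^{j-\gamma}+4^{\gamma-j}-2\big)\le0.
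\]
Every bracket is positive because $\gamma$ is not an integer. So all $a_j$ vanish, which contradicts $I(1)=1$.

By induction, $I(x,2^{1-j})\le4^\gamma I(x,2^{-j})$ for all $j\ge1$. The local maximum principle now gives \eqref{e:doubling} with constant $C(n,\Lambda)$ for $r\le1/8$. For larger $r$ it follows from the lower bound on $I(x,1/8)$. Theorem \ref{t:nodal} completes the proof.
\end{proof}

\end{document}
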